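\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}

\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title[Soliton Resolution on Star Graphs]{Soliton Resolution on Star Graphs with a Dominant Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing cubic nonlinear Schr\"{o}dinger equation on a star graph in which one edge carries at least half of the total weight. This covers the balanced star graphs with one incoming edge, and the standard Kirchhoff graph with data that agree on at least half of the edges. For every finite-energy solution, with no smallness, decay, or genericity assumption, we prove that the Zakharov--Shabat eigenvalues associated with the edges converge as $t\to\infty$. Outside a set of times of density zero, the solution resolves on the whole graph into multisolitons with exactly these limiting eigenvalues and a remainder that vanishes uniformly. If the dominance is strict, the state left at the vertex is the same even multisoliton on all edges. In that case every solution with less energy than the half-soliton of equal mass sends a multisoliton to infinity along one edge.
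\end{abstract}

\maketitle

\section{Introduction}

A junction of thin waveguides is commonly modeled by the nonlinear Schr\"{o}dinger equation (NLS) on a star graph \cite{Noja}. For the focusing cubic nonlinearity the equation is integrable on each edge \cite{ZS}, but the vertex does not preserve the scattering data. It can split a soliton, reflect it, or turn a part of it into radiation. The basic dynamical question is what remains after a long time, both at the vertex and on the edges.

The stationary problem is well understood. A Kirchhoff star graph with three or more edges has no ground state \cite{AST}. Its symmetric standing wave, the half-soliton, is a saddle point of the energy at fixed mass \cite{ACFN2,KP1}. Kairzhan and Pelinovsky \cite{KP1} proved that the half-soliton is nonlinearly unstable. They predicted that the instability destroys it and produces a solitary wave that escapes along one edge. Their argument follows the solution until it leaves a small neighborhood of the half-soliton.

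The balanced star graphs of \cite{Sobirov} have weights chosen so that suitably symmetric waves cross the vertex without reflection. With one incoming edge, the momentum on such a graph is monotone in time \cite{KP2}. Kairzhan, Pelinovsky, and Goodman \cite{KPG} deduced that shifted states drift to the vertex, and they followed the later evolution numerically.

Other time-dependent results concern special regimes. A fast soliton splits at the vertex, and the outgoing waves were followed for a finite time in \cite{ACFN1}. A slow soliton is reflected and stays close to the soliton family \cite{CN}. Small localized solutions exhibit modified scattering \cite{AIMMU}. For large data, resolution into solitons and radiation was obtained on the line by Riemann--Hilbert methods, under decay and spectral assumptions \cite{BJM}. These methods also apply to a point interaction for even data, where the problem remains integrable \cite{DP}.

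Here we prove soliton resolution for all finite-energy solutions on star graphs with a dominant edge. The statement holds on the whole graph. In particular it includes the vertex and the waves of zero asymptotic speed, whose interaction with the vertex need never stop. We show that the eigenvalues, although not conserved, have limits, and we identify the states that the vertex can retain. As a consequence we confirm the prediction of \cite{KP1} in the cubic case, with the escaping wave identified as a multisoliton.

The starting point is the momentum identity of \cite{KP2}, which makes certain derivatives at the vertex square integrable in time. We insert them in the time part of the Lax pair, as is customary for half-line problems \cite{FIS}. This shows that the Weyl functions of different edges differ by a square integrable function of time. The Kirchhoff condition then makes the time derivative of a weighted sum of logarithms of transmission coefficients quadratic in these two small quantities, so the sum converges. A second argument shows that all limit profiles are reflectionless. It is similar in spirit to the theorem of Remling \cite{Remling}, but the spectral problem here is not self-adjoint, and the proof rests on a sharp bound for space-time transfer matrices. We use the spectral definition of multisolitons of Koch and Tataru \cite{KT}. The idea of factoring the transmission coefficient along a profile decomposition is taken from Killip and Vi\c{s}an \cite{KV}.

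Section 2 contains the statements. The behavior at the vertex and the convergence of the eigenvalues are established in Section 3, and the resolution in Section 4. The half-soliton is treated in Section 5.

\section{Main results}

Let $\Gamma$ consist of $N\geq 2$ copies of $\R^+$ joined at the origin, with weights $w_1,\dots,w_N>0$. For $\Psi=(\psi_1,\dots,\psi_N)$ we use the spaces
\begin{align*}
H^1_\Gamma&:=\Big\{\Psi\in \oplus_{j=1}^N H^1(\R^+):\ \psi_1(0)=\dots=\psi_N(0)\Big\},\\
H^2_\Gamma&:=\Big\{\Psi\in H^1_\Gamma\cap \oplus_{j=1}^N H^2(\R^+):\ \sum_{j=1}^N w_j\psi_j'(0)=0\Big\},
\end{align*}
and we consider the equation
\begin{equation}\label{nls}
i\partial_t\Psi+\Delta\Psi+2|\Psi|^2\Psi=0 .
\end{equation}
The operations act componentwise, and $\Delta$ has domain $H^2_\Gamma$. Equal weights give the standard Kirchhoff graph. The model of \cite{KP2,KPG} corresponds to $w_j=\alpha_j^{-2}$, after the $j$-th component is multiplied by $\alpha_j$. The mass and the energy are
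$$
M(\Psi)=\sum_j w_j\|\psi_j\|_{L^2}^2,\qquad E(\Psi)=\sum_j w_j\left(\|\psi_j'\|_{L^2}^2-\|\psi_j\|_{L^4}^4\right).
$$
The same letters denote the unweighted functionals on $\R$.

The operator $\Delta$ is self-adjoint in the weighted $L^2$ space, with form domain $H^1_\Gamma$, and the nonlinearity is a smooth map of $H^1_\Gamma$. Hence (\ref{nls}) is locally well posed in $H^1_\Gamma$. By conservation of $M$ and $E$ and the Gagliardo--Nirenberg inequality, solutions are global and bounded in $H^1_\Gamma$. The word \emph{solution} always refers to this class.

We assume throughout that the first edge is \emph{dominant}:
\begin{equation}\label{dom}
w_1\geq w_*:=w_2+\dots+w_N .
\end{equation}
We speak of the \emph{strict} case if $w_1>w_*$ and of the \emph{balanced} case if $w_1=w_*$.

\begin{remark}\label{rem-merge}
Edges with equal initial data carry equal components for all time, and they can be merged by adding their weights. Thus our results apply on the standard Kirchhoff graph whenever the data agree on at least half of the edges. For $N\geq3$, the strict case includes an arbitrary wave sent towards the vertex along one edge.
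\end{remark}

We unfold a solution into functions $q_j(t,\cdot)\in H^1(\R)$, $j\in J$, as follows:
\begin{itemize}
\item in the strict case, $J=\{1,\dots,N\}$ and $q_j(t,x)=\psi_j(t,|x|)$;
\item in the balanced case, $J=\{2,\dots,N\}$, $q_j(t,x)=\psi_j(t,x)$ for $x\geq 0$, and $q_j(t,x)=\psi_1(t,-x)$ for $x\leq0$.
\end{itemize}

For $f\in L^2(\R)$ and $\lambda=\xi+iy$ in the upper half-plane $\C^+$, the Zakharov--Shabat system
\begin{equation}\label{ZS}
\partial_x\varphi=U\varphi,\qquad U=\begin{pmatrix}-i\lambda& f\\ -\bar f& i\lambda\end{pmatrix},
\end{equation}
has Jost solutions $e^{\pm i\lambda x}u^\pm_f(x,\lambda)$, with $u_f^-\to e_1=(1,0)^T$ as $x\to-\infty$ and $u_f^+\to e_2=(0,1)^T$ as $x\to+\infty$. The reciprocal transmission coefficient is
$$
a_f(\lambda):=\det(u_f^-,u_f^+).
$$
It belongs to the class $\mathcal A$ of analytic functions on $\C^+$ with $|a|\leq1$ and $a(iy)=1+O(1/y)$ as $y\to\infty$; see Lemma \ref{lem-jost}. By the canonical factorization, every $a\in\mathcal A$ has a unique representation
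\begin{equation}\label{canon}
-\log|a(\lambda)|=\sum_{\zeta\in\Lambda(a)}\log\left|\frac{\lambda-\bar\zeta}{\lambda-\zeta}\right|+\int_\R\frac{y\,d\mu_a(s)}{|\lambda-s|^2},
\end{equation}
where $\Lambda(a)$ is the multiset of zeros and $\mu_a$ is a nonnegative measure. Moreover,
\begin{equation}\label{total}
2\sum_{\zeta\in\Lambda(a)}\im\zeta+\mu_a(\R)=-\lim_{y\to\infty}y\log|a(iy)|<\infty .
\end{equation}
For $a=a_f$ we write $\Lambda(f)$ and $\mu_f$, and we call the points of $\Lambda(f)$ the \emph{eigenvalues} of $f$. Then (\ref{total}) is the trace formula
\begin{equation}\label{trace}
\|f\|_{L^2}^2=4\sum_{\zeta\in\Lambda(f)}\im\zeta+2\mu_f(\R).
\end{equation}

\begin{definition}
A function $Q\in H^1(\R)$ is a multisoliton if $\mu_Q=0$, that is, if its eigenvalues carry all of its mass.
\end{definition}

When $\Lambda(Q)$ is finite, these are the classical explicit multisolitons, with multiple eigenvalues allowed \cite{KT}. A single eigenvalue $\xi+i\eta/2$ gives $e^{-2i\xi x}\eta\sech(\eta x)$, up to phase and translation. This is the soliton of amplitude $\eta$ and velocity $-4\xi$. For general $H^1$ data we also have to allow infinitely many eigenvalues.

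\begin{theorem}\label{thm-vertex}
Assume (\ref{dom}) and let $\Psi$ be any solution of (\ref{nls}).
\begin{itemize}
\item[(i)] For all $j,k\in J$, $q_j(t)-q_k(t)\to0$ locally uniformly as $t\to\infty$.
\item[(ii)] There are multisets $\Lambda_j\subset\C^+$, $j\in J$, and a finite measure $\mu_\infty$ on $\R$ with the following property. If $t_n\to\infty$ and $a_{q_j(t_n)}\to a_j^*$ locally uniformly for all $j\in J$, then
$$
\Lambda(a_j^*)=\Lambda_j,\qquad \sum_{j\in J}w_j\mu_{a_j^*}=\mu_\infty .
$$
\end{itemize}
Consequently, the eigenvalues of $q_j(t)$ converge to $\Lambda_j$ as $t\to\infty$, locally in $\C^+$ and with multiplicities.
\end{theorem}

The next theorem is our main result. A set $\mathcal E\subset[0,\infty)$ has density zero if $|\mathcal E\cap[0,T]|=o(T)$.

\begin{theorem}\label{thm-resolution}
Assume (\ref{dom}) and let $\Psi$ be any solution of (\ref{nls}). There is a set $\mathcal E$ of density zero for which the following holds. Every sequence $t_n\to\infty$ has a subsequence along which, for each $j\in J$,
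\begin{equation}\label{decomp}
q_j(t_n)=\sum_{k=1}^{l}Q^k(\cdot-x_n^k)+r_n^l,\qquad \lim_{l\to l_*}\limsup_{n\to\infty}\|r_n^l\|_{L^\infty(\R)}=0 .
\end{equation}
Here $0\leq l_*\leq\infty$, the profiles $Q^k\in H^1(\R)$ are nonzero, and $|x_n^k-x_n^{k'}|\to\infty$ for $k\neq k'$. Moreover:
\begin{itemize}
\item[(i)] The union of the multisets $\Lambda(Q^k)$, with multiplicities added, is exactly $\Lambda_j$.
\item[(ii)] The limit $v_k=\lim x_n^k/t_n$ is finite, and all eigenvalues of $Q^k$ have real part $-v_k/4$.
\item[(iii)] Every $Q^k$ is a multisoliton if the times $t_n$ lie outside $\mathcal E$, or if $\mu_\infty(\{0\})=0$. For an arbitrary sequence, $Q^k$ is a multisoliton if $v_k\neq0$, and $\mu_{Q^k}$ is supported in $\{0\}$ if $v_k=0$.
\item[(iv)] The profile at the vertex, $\lim q_j(t_n)$, is the same for all $j\in J$. In the strict case it is even.
\end{itemize}
\end{theorem}

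\begin{remark}
In the strict case, the vertex thus retains the same even multisoliton on every edge, possibly zero, with purely imaginary eigenvalues. Each such state occurs, because even solutions on the line give solutions on $\Gamma$. Examples are the half-soliton and the breather with datum $2\sech x$ on every edge.
\end{remark}

\begin{remark}
The exceptional times are needed only to exclude a point mass of $\mu_{Q^k}$ at $\lambda=0$. Such a mass would come from spectrum collapsing onto the origin, as in the rogue waves of infinite order \cite{BLM}. We do not know whether $\mathcal E$ can always be taken empty. We give no asymptotic formula for the remainder or for the phases. Data on the standard graph that do not agree on half of the edges are not covered.
\end{remark}

Let $w=w_1+w_*$. The half-soliton $\Phi_\eta$ equals $\eta\sech(\eta x)$ on every edge. It has mass $M=w\eta$ and energy $-M^3/(3w^2)$.

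\begin{theorem}\label{thm-escape}
Assume $w_1>w_*$, and let $\Psi$ be any solution whose mass and energy satisfy
\begin{equation}\label{below}
E<-\frac{M^3}{3w^2}.
\end{equation}
Then there are an edge $j\geq2$, a velocity $v\geq0$, and an amplitude $\eta\geq\sqrt{-3E/M}>M/w$ with the following property. Every sequence $t_n\to\infty$ has a subsequence, and points $x_n\to+\infty$ with $x_n/t_n\to v$, such that
$$
\psi_j(t_n,\cdot+x_n)\to Q\quad\mbox{locally uniformly},\qquad -\frac v4+\frac{i\eta}{2}\in\Lambda(Q).
$$
The profile $Q$ has mass at least $2\eta$. It is a multisoliton if $v>0$ or if the times $t_n$ lie outside $\mathcal E$. Condition (\ref{below}) holds on an open subset of $H^1_\Gamma$ whose closure contains $\Phi_1$.
\end{theorem}

\begin{remark}
On the standard graph with $N\geq3$, take data that agree on all edges but one and satisfy (\ref{below}). By Remark \ref{rem-merge}, the wave escapes along the remaining edge, as predicted in \cite{KP1}. For $N=3$ it takes away more than two thirds of the mass. We do not claim that $v>0$.
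\end{remark}

Sections 3, 4, and 5 contain the proofs of Theorems \ref{thm-vertex}, \ref{thm-resolution}, and \ref{thm-escape}. Constants may depend on the weights and on the $H^1$ bound of the solution.

\section{Proof of Theorem \ref{thm-vertex}}

We first collect the facts about (\ref{ZS}) that we need. They are essentially known, and we include short proofs because $f$ need not be integrable. The operator
$$
(Kg)(x)=\int_x^\infty e^{2i\lambda(s-x)}g(s)\,ds
$$
has norm at most $1/(2y)$ on every $L^p$, and at most $1/(2\sqrt y)$ from $L^2$ to $L^\infty$. The Hermitian part of $U$ has norm $|y|$, so solutions of (\ref{ZS}) satisfy $|\varphi(x)|\leq e^{|y||x-x'|}|\varphi(x')|$.

\begin{lemma}\label{lem-jost}
Let $f\in L^2(\R)$. The vectors $u_f^\pm$ exist, are analytic in $\lambda\in\C^+$, and depend smoothly on $f$. They have the following properties, with the obvious analogues for $u^-$.
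\begin{itemize}
\item[(a)] We have $0<|u^+|\leq1$ and
\begin{equation}\label{jost-bound}
|u_1^+(x)|\leq\frac{\|f\|_{L^2(x,\infty)}}{2\sqrt y},\qquad |u_2^+(x)-1|\leq\frac{\|f\|^2_{L^2(x,\infty)}}{2y}.
\end{equation}
Moreover, $a_f\in\mathcal A$, (\ref{trace}) holds, and $\im\zeta\leq\|f\|_{L^\infty}$ for $\zeta\in\Lambda(f)$.
\item[(b)] A solution of (\ref{ZS}) that is $O(e^{-yx})$ as $x\to+\infty$ is a multiple of $e^{i\lambda x}u^+$.
\item[(c)] Let $f_n$ be bounded in $H^1$ and converge to $f$ locally uniformly. Along a subsequence, $u^\pm_{f_n}\to\alpha_\pm u_f^\pm$ locally uniformly in $(x,\lambda)$, for some $\alpha_\pm\in\mathcal A$. In particular, $a_{f_n}\to\alpha_-a_f\alpha_+$.
\item[(d)] If $u_f^+(0,\lambda)$ and $u_g^+(0,\lambda)$ are parallel for $\lambda$ in an open set, then $f=g$ on $\R^+$.
\end{itemize}
\end{lemma}

\begin{proof}
The equations for $u^+$ are $u_1^+=-K(fu_2^+)$ and $u_2^+=1+\int_x^\infty\bar fu_1^+$. Eliminating $u_1^+$ gives a Volterra equation whose kernel has an integrable majorant. This yields existence, analyticity, and smoothness. Since $\partial_x|u^+|^2=4y|u_1^+|^2$, we have $|u^+|\leq1$, and (\ref{jost-bound}) follows.

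Next, $a_f=u_2^+(-\infty)=1-\int\bar fK(fu_2^+)$. For $\lambda=iy$ and $y\to\infty$, the operators $2yK$ tend strongly to the identity. Thus $y(1-a_f(iy))\to\frac12\|f\|_{L^2}^2$, which gives (\ref{trace}). A zero of $a_f$ is an eigenvalue of a perturbation of norm $\|f\|_{L^\infty}$ of the self-adjoint operator ${\rm diag}(i\partial_x,-i\partial_x)$. This proves (a).

In (b), the Wronskian of the two solutions is constant and tends to zero. In (c), the theorems of Montel and Arzel\`a--Ascoli give a limit bounded by one. By (b) it equals $\alpha_+(\lambda)u_f^+$. Letting $x\to\infty$ and using (\ref{jost-bound}) for $f_n$, we find $\alpha_+\in\mathcal A$.

For (d) we use the Liouville argument familiar from the Borg--Marchenko theorem. By analyticity, $u_g^+(0)=c(\lambda)u_f^+(0)$ on $\C^+$. Let $S_f$ and $S_g$ be the fundamental matrices equal to the identity at $0$. Fix $x>0$ and put $Y=S_f(x)S_g(x)^{-1}$. This matrix is entire in $\lambda$, $|Y|\leq e^{2|y|x}$, and $Y(\bar\lambda)^*=Y(\lambda)^{-1}$. It maps $u_g^+(x)$ to $c\,u_f^+(x)$, and $e^{i\lambda x}S_ge_1$ to $e^{i\lambda x}S_fe_1$. The last two vectors are the vectors $u^-$ of the potentials cut off to $\R^+$. By (a), $Y\to I$ as $y\to\infty$, uniformly in $\xi$. Hence $Y$ is bounded and $Y\equiv I$. Thus $S_f=S_g$ on $\R^+$, and so $f=g$ there.
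\end{proof}

Call a solution \emph{regular} if $\Psi(0)\in H^2_\Gamma$ and $\Delta\Psi(0)\in H^1_\Gamma$. These data form the domain of the generator of $e^{it\Delta}$ on $H^1_\Gamma$. They are dense, and the components of a regular solution lie in $C^1(\R,H^1)\cap C(\R,H^3)$ by \cite[Theorem 6.1.5]{Pazy}. We compute with regular solutions and then pass to the limit in $H^1_\Gamma$ on bounded time intervals.

For a regular solution the unfolded functions satisfy
\begin{equation}\label{forced}
i\partial_tq_j+\partial_x^2q_j+2|q_j|^2q_j=h_j(t)\delta_0,\qquad h_j:=\partial_xq_j(t,0+)-\partial_xq_j(t,0-).
\end{equation}
Define
$$
L(t):=\sum_{j=2}^N\frac{w_j}{w_*}\im\int_0^\infty\bar\psi_j\psi_j'\,dx-\im\int_0^\infty\bar\psi_1\psi_1'\,dx .
$$
In the balanced case, the monotonicity of $L$ is Lemma 6.1 of \cite{KP2}. The same computation works under (\ref{dom}).

\begin{lemma}\label{lem-momentum}
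For a regular solution, $\sum_{j\in J}w_jh_j=0$ and
\begin{equation}\label{dissipation}
|h_j|^2+|\partial_xq_j(t,0\pm)-\partial_xq_k(t,0\pm)|^2\leq CL'(t),\qquad j,k\in J.
\end{equation}
For every solution, $L$ is bounded and nondecreasing. Hence $\varrho(t):=(L(\infty)-L(t))^{1/2}$ tends to zero.
\end{lemma}

\begin{proof}
Put $g=\psi_j(t,0)$ and $z_j=\psi_j'(t,0)$. Integration by parts gives
$$
\frac{d}{dt}\im\int_0^\infty\bar\psi_j\psi_j'\,dx=|z_j|^2+|g|^4-\im(\bar g\,\partial_tg).
$$
The last two terms do not depend on $j$. Let $z=\sum_{j\geq2}w_jz_j/w_*$. The Kirchhoff condition reads $z_1=-w_*z/w_1$, so that
$$
L'=\sum_{j=2}^N\frac{w_j}{w_*}|z_j-z|^2+\Big(1-\frac{w_*^2}{w_1^2}\Big)|z|^2 .
$$
In the strict case $L'$ controls all $|z_j|^2$, and $h_j=2z_j$. In the balanced case $\partial_xq_j(t,0-)=z$ and $h_j=z_j-z$. The assertions follow.
\end{proof}

The time part of the Lax pair is
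$$
V=\begin{pmatrix}-2i\lambda^2+i|q|^2&2\lambda q+i\partial_xq\\ -2\lambda\bar q+i\partial_x\bar q&2i\lambda^2-i|q|^2\end{pmatrix}.
$$
For a regular solution and $q=q_j$, we have $\partial_tU-\partial_xV+[U,V]=0$ for $x\neq0$. Therefore $(\partial_t-V)e^{\pm i\lambda x}u^\pm$ solves (\ref{ZS}) for $\pm x>0$. By Lemma \ref{lem-jost}(b) and the limit $x\to\pm\infty$,
\begin{equation}\label{time-jost}
\partial_tu^\pm=(V\mp2i\lambda^2)u^\pm,\qquad \pm x\geq0,
\end{equation}
where at $x=0$ we use the one-sided value $V^\pm$ of $V$.

Write $u_j^\pm=u^\pm_{q_j(t)}(0,\lambda)$ and $a_j=a_{q_j(t)}$. Fix a closed disc $D\subset\C^+\setminus i\R$ on which $y$ is so large that $|u_j^+-e_2|$ and $|u_j^--e_1|$ are at most $\frac1{10}$ for all $t$ and $j$. On $D$ we define
$$
W_{jk}^\pm(t,\lambda):=\det(u_j^\pm,u_k^\pm),\qquad A(t,\lambda):=\sum_{j\in J}w_j\log a_j(t,\lambda).
$$
The time derivative of a single $\log a_j$ is linear in $h_j$, which is only known to be square integrable. The next lemma shows that the weighted sum behaves better.

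\begin{lemma}\label{lem-key}
For every solution and every $\lambda\in D$, we have $W_{jk}^\pm(t,\lambda)\to0$ as $t\to\infty$, and
\begin{equation}\label{A-conv}
|A(t',\lambda)-A(t,\lambda)|\leq C\varrho(t),\qquad t'\geq t\geq 0 .
\end{equation}
\end{lemma}

\begin{proof}
Let the solution be regular, and let $W=W_{jk}^\pm$. All $q_j$ have the same value at $x=0$, so $|V_j^\pm-V_k^\pm|\leq C\sqrt{L'}$ by (\ref{dissipation}). Since $V$ is traceless, (\ref{time-jost}) gives
$$
\partial_tW=\mp4i\lambda^2W+\det\big((V_j^\pm-V_k^\pm)u_j^\pm,u_k^\pm\big)=\mp4i\lambda^2W+O(\sqrt{L'}).
$$
Thus $\partial_t|W|^2=\pm8\im(\lambda^2)|W|^2+O(|W|\sqrt{L'})$. We have $\im(\lambda^2)\neq0$ on $D$, $|W|\leq1$, and $L$ is bounded. Integration yields
\begin{equation}\label{W-L2}
\int_0^\infty|W|^2dt\leq C,\qquad |W(t)|^2\leq C\int_t^{t+1}|W|^2ds+C\big(L(t+1)-L(t)\big).
\end{equation}

The matrix $V_j^+-V_j^-$ has zero diagonal and off-diagonal entries $ih_j$ and $i\bar h_j$. By (\ref{time-jost}), $\partial_ta_j=\det(u_j^-,(V_j^+-V_j^-)u_j^+)$. In terms of the Weyl functions $m_j^+=u_{j,1}^+/u_{j,2}^+$ and $m_j^-=u_{j,2}^-/u_{j,1}^-$, this reads
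$$
\partial_t\log a_j=i\,\frac{\bar h_jm_j^+-h_jm_j^-}{1-m_j^+m_j^-}.
$$
Fix $k\in J$. If we replace every $m_j^\pm$ by $m_k^\pm$, the weighted sum of the right-hand sides vanishes, because $\sum w_jh_j=0$. Since $|m_j^\pm-m_k^\pm|\leq C|W_{jk}^\pm|$, we obtain
$$
|\partial_tA|\leq C\sqrt{L'}\sum_{j\in J}\big(|W_{jk}^+|+|W_{jk}^-|\big).
$$
By (\ref{W-L2}), $|A(t')-A(t)|\leq C(L(t')-L(t))^{1/2}$. This inequality and (\ref{W-L2}) extend to all solutions by approximation, and they imply the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-vertex}]
Let $t_n\to\infty$. Along a subsequence, $q_j(t_n)\to Q_j$ locally uniformly for all $j\in J$. By Lemmas \ref{lem-key} and \ref{lem-jost}(c), the vectors $u^+_{Q_j}(0)$ and $u^+_{Q_k}(0)$ are parallel on $D$. By Lemma \ref{lem-jost}(d), $Q_j=Q_k$ on $\R^+$. They agree on $\R^-$ as well, by the definition of the unfolding. This proves (i).

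The functions $a_j(t,\cdot)$ form a normal family whose limits lie in $\mathcal A$. Let $(a_j^*)_{j\in J}$ be a limit along $t_n\to\infty$. By (\ref{A-conv}), the restriction of $\sum w_j\log a_j^*$ to $D$ does not depend on the sequence. By analytic continuation, neither do the functions $\sum w_j(a_j^*)'/a_j^*$ and $\sum w_j\log|a_j^*|$ on $\C^+$. Let $Z$ be the discrete set of poles of the first function. The weights are positive, so residues cannot cancel, and all zeros of all limits $a_j^*$ lie in $Z$.

Take a small circle around $\zeta\in Z$ that neither meets nor encloses another point of $Z$. For all large $t$, $a_j(t,\cdot)$ has no zero on this circle, since otherwise some limit would have one. By continuity in $t$, the number of zeros inside is eventually constant. By Hurwitz's theorem, this number is the multiplicity of $\zeta$ in every limit $a_j^*$. Thus $\Lambda_j:=\Lambda(a_j^*)$ does not depend on the sequence. By (\ref{canon}), the same is then true of $\sum w_j\mu_{a_j^*}$.
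\end{proof}

\section{Proof of Theorem \ref{thm-resolution}}

Fix $j\in J$ and write $q=q_j$. A \emph{limit profile with velocity} $v\in[-\infty,\infty]$ is a locally uniform limit
\begin{equation}\label{profile}
Q=\lim_{n\to\infty}q(t_n,\cdot+x_n),\qquad t_n\to\infty,\quad x_n/t_n\to v .
\end{equation}
The proof has five steps. The first bounds the transfer matrices between distant points of space-time. The second confines the spectrum of $Q$ to the line $\re\lambda=-v/4$. The third removes the possible point mass of $\mu_Q$ when $v\neq0$, and the fourth removes it at most times when $v=0$. The fifth shows that the profiles account for all of $\Lambda_j$.

In Steps 1--3 we use only that $q$ is a limit of regular solutions of (\ref{forced}) with $|h|^2\leq CL'$. This property is preserved by the reflection $x\mapsto-x$, which acts on the spectrum by $\lambda\mapsto-\bar\lambda$. Translations do not change $a_Q$. We may therefore assume in these steps that either $x_n\to+\infty$ or $x_n\equiv0$.

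\subsection{Step 1: Transfer matrices}

For $P=(t,x)$ we write $u^\pm(P)=u^\pm_{q(t)}(x,\lambda)$ and
$$
\theta(P)=\lambda x+2\lambda^2t,\qquad\mbox{so that}\qquad \im\theta(P)=y(x+4\xi t).
$$
Let $\Pi=[0,\infty)^2$ and $O=(0,0)$.

\begin{lemma}\label{lem-transfer}
There are matrices $T(P)$, $P\in\Pi$, that are entire in $\lambda$, have determinant one, and solve (\ref{ZS}) in $x$, with $T(O)=I$, such that $T(P,P'):=T(P)T(P')^{-1}$ satisfies
\begin{align}
&|T(P,P')|\leq\exp\big(C|y|(1+|\lambda|)|P-P'|\big),\label{T1}\\
&T(P,P')u^+(P')=e^{i\theta(P-P')}u^+(P),\label{T2}\\
&\big|e^{2i\lambda^2}T\big((t+1,0),(t,0)\big)u^-(t,0)-u^-(t+1,0)\big|\leq C(\lambda)\varrho(t).\label{T3}
\end{align}
Here $\lambda\in\C$ in (\ref{T1}), and $\lambda\in\C^+$ in (\ref{T2}) and (\ref{T3}).
\end{lemma}

\begin{proof}
For a regular solution, let $T$ solve the compatible equations $\partial_xT=UT$ and $\partial_tT=VT$ in $\Pi$. The Hermitian part of $V$ does not involve $\partial_xq$, and its norm is at most $|y|(4|\xi|+2|q|)$. This gives (\ref{T1}). Equation (\ref{time-jost}) gives (\ref{T2}). It also gives (\ref{T3}), with $(L(t+1)-L(t))^{1/2}$ in place of $\varrho(t)$, by Duhamel's formula and $|V^+-V^-|=|h|$.

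For a general solution, take regular approximations. By (\ref{T1}), their matrices $T(P)$ form a normal family for each $P$. The limit along a fixed free ultrafilter has all the stated properties.
\end{proof}

The following bound is uniform up to the real axis, although the spectrum of $q(t)$ may accumulate there.

\begin{lemma}\label{lem-sharp}
Let $I$ be a compact interval and let $\delta,R>0$. There is $C$ such that, if $P,P'\in\Pi$ and $P-P'=(\tau,\sigma)$ satisfies $\sigma+4\xi\tau\geq\delta|P-P'|$ for all $\xi\in I$, then
$$
\big|e^{i\theta(P-P')}T(P,P')\big|\leq e^{Cy},\qquad \xi\in I,\quad 0\leq y\leq R .
$$
\end{lemma}

\begin{proof}
By (\ref{T1}) we may assume $|P-P'|\geq1$. The function $F(\lambda)=\log|e^{i\theta(P-P')}T(P,P')|$ is continuous and subharmonic in $\C$, and $F\leq0$ on $\R$. The hypothesis holds with $\delta/2$ on the $\delta/8$-neighborhood $I'$ of $I$. Let $\xi\in I'$ and $0<y<3R$.

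Divide the segment from $P'$ to $P$ by points $P_0=P',\dots,P_l=P$ into equal pieces of length between $1$ and $2$. Put $b_k=e^{i\theta(P_k)}|u^+(P_k)|$. At $P_k$ use the orthonormal basis of determinant one whose first vector is $u^+(P_k)/|u^+(P_k)|$. By (\ref{T1}) and (\ref{T2}), in these bases
$$
T(P_k,P_{k-1})=\begin{pmatrix}b_k/b_{k-1}&c_k\\0&b_{k-1}/b_k\end{pmatrix},\qquad|c_k|\leq C .
$$
The product of these matrices has diagonal entries $(b_l/b_0)^{\pm1}$ and upper right entry $\sum_kc_kb_lb_0/(b_kb_{k-1})$. Put $G_k=-\log|u_2^+(P_{l-k})|\geq0$. Since $|u^+_2|\leq|u^+|\leq1$, we get
$$
e^{F}\leq C\sum_{k=0}^l\frac{e^{-2\im\theta(P_l-P_k)}}{|u^+(P_k)|^2}\leq C\sum_{k=0}^le^{2G_k-\delta yk}.
$$
We use half of the exponential decay to sum the series. For the other half we use $(s-s')_+\leq s^3/s'^2$. This gives
\begin{equation}\label{F-bound}
F\leq\log\frac Cy+\sum_{k=0}^l\Big(2G_k-\frac{\delta yk}{2}\Big)_+\leq\log\frac Cy+2G_0+\frac C{y^2}\sum_{k=1}^l\frac{G_k^3}{k^2}.
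\end{equation}

Now let $\dist(\xi,I)<\delta/16$ and $0<y<2R$. Let $B$ be the disc with center $\lambda$ and radius $cy$, where $c=c(\delta,R)\leq\frac14$ is so small that (\ref{F-bound}) holds on $B$. We estimate $G_k$ in $L^3(B)$ with normalized area measure. By (\ref{jost-bound}), the function $u_2^+(P_{l-k})$ lies in $\mathcal A$, and the quantity (\ref{total}) for it is bounded by a constant. The integral term in (\ref{canon}) is thus at most $C/y$ on $B$. The term of a zero $\zeta$, evaluated at $\lambda'\in B$, is
$$
\frac12\log\Big(1+\frac{4\im\lambda'\,\im\zeta}{|\lambda'-\zeta|^2}\Big).
$$
Its norm is at most $C\im\zeta/y$. Indeed, this bound holds pointwise if $|\zeta-\lambda|\geq y/2$. Otherwise $\im\zeta\geq y/2$, and the norm is bounded by scaling. By Minkowski's inequality, $\|G_k\|_{L^3(B)}\leq C/y$. Averaging (\ref{F-bound}) over $B$ gives $F(\lambda)\leq Cy^{-5}$.

Extend $\max(F,0)$ by zero to the lower half-plane. The result is subharmonic and is majorized by $C|y|^{-5}$ in the rectangle $\dist(\xi,I)<\delta/16$, $|y|<2R$. By the Levinson--Sj\"oberg theorem \cite{Domar}, subharmonic functions with a common majorant $C|y|^{-p}$ in a rectangle are uniformly bounded above on its compact subsets. Thus $F\leq C$ on a rectangle based on $\R$ and slightly larger than $I\times[0,R]$. Since $F\leq0$ on the base, comparison with the harmonic measure of the other three sides gives $F\leq Cy$ on $I\times[0,R]$.
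\end{proof}

\subsection{Step 2: Localization of the spectrum of a limit profile}

Let $Q$ be as in (\ref{profile}), and from now on put $P_n=(t_n,x_n)$. By Lemma \ref{lem-jost}(c) we may assume that
\begin{equation}\label{alpha}
u^\pm(t_n,x_n+x)\to\alpha_\pm u_Q^\pm(x),\qquad\alpha_\pm\in\mathcal A .
\end{equation}

\begin{lemma}\label{lem-left}
Let $\mathcal R\subset\C^+$ be an open rectangle, disjoint from $i\R$ if $x_n\equiv0$. Let $\chi_n(P)=e^{i\theta(P)}T(P)\chi_n(O)$ be vectors analytic in $\mathcal R$. Assume that
$$
\limsup_{n\to\infty}\ \sup_{\mathcal R}|\chi_n(P_n+P)|\leq C,
$$
with one constant $C$, for every $P\in\R^2$ such that $P_n+P\in\Pi$ for large $n$. Then, along a subsequence, $\chi_n(P_n)\to\beta u_Q^-(0)$ with $\beta$ analytic in $\mathcal R$.
\end{lemma}

\begin{proof}
By Montel's theorem we may assume $\chi_n(P_n)\to\chi_\infty$. If $x_n\to\infty$, then $e^{-i\lambda x}\chi_n(t_n,x_n+x)$ converges to a solution of (\ref{ZS}) with potential $Q$. This solution is $O(e^{yx})$ as $x\to-\infty$, and Lemma \ref{lem-jost}(b) applies.

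If $x_n\equiv0$, let $d_n(s)=\det(\chi_n,u^-)(t_n+s,0)$ for $s\in\mathbb Z$. By (\ref{T3}), $d_n(s+1)=e^{4i\lambda^2}d_n(s)+o(1)$. Any limit of $d_n$ is therefore a geometric sequence bounded on $\mathbb Z$. It vanishes, since $|e^{4i\lambda^2}|\neq1$. Hence $\alpha_-\det(\chi_\infty,u_Q^-(0))=0$, and $\alpha_-\not\equiv0$.
\end{proof}

\begin{lemma}\label{lem-local}
If $Q\neq0$, then $v$ is finite. With $\xi_0=-v/4$, all eigenvalues of $Q$ have real part $\xi_0$, and $\mu_Q$ is supported in $\{\xi_0\}$.
\end{lemma}

\begin{proof}
We compare two distant appearances of the same profile. Pass to a subsequence with $|P_n|=o(|P_{n+1}|)$. Then $P_{n+1}-P_n$ and $P_n$ have the same limiting direction $(\tau,\sigma)$. The number $\sigma+4\xi\tau$ has the sign of $\xi-\xi_0$, where $\xi_0=-\infty$ if $v=\infty$.

Let $I$ be a compact interval not containing $\xi_0$, and let $\mathcal R$ be the interior of $I\times[0,R]$. Put $(A_n,B_n)=(P_{n+1},P_n)$ if $I$ lies to the right of $\xi_0$, and $(A_n,B_n)=(P_n,P_{n+1})$ otherwise. Fix $X>0$, let $B_n'=B_n+(0,X)$, and define
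$$
\chi_n(P)=e^{i\theta(P-B_n')}T(P,B_n')e_1 .
$$
For each fixed $P$ and all large $n$, Lemma \ref{lem-sharp} applies to the pair $(A_n+P,B_n')$, with $\delta$ independent of $P$ and $X$. By Lemma \ref{lem-left}, along a subsequence,
$$
\chi_n(A_n)\to\beta u_Q^-(0),\qquad|\beta u_Q^-(0)|\leq e^{Cy}\quad\mbox{on }\mathcal R .
$$
By (\ref{T2}), $\det(\chi_n(A_n),u^+(A_n))=u_2^+(B_n')$. The factor $\alpha_+$ in (\ref{alpha}) is the same along $A_n$ and along $B_n$. It cancels in the limit, and we are left with
$$
\beta\,a_Q=u_{Q,2}^+(X).
$$
Since $|u_Q^-(-X)|\leq e^{2Xy}|u_Q^-(0)|$, we conclude that
\begin{equation}\label{lower}
|a_Q|\geq e^{-(C+2X)y}|b_X|\quad\mbox{on }\mathcal R,\qquad b_X:=u_{Q,2}^+(X)\,u_{Q,1}^-(-X)\in\mathcal A .
\end{equation}
By (\ref{jost-bound}), $b_X\to1$ pointwise as $X\to\infty$. So $a_Q$ has no zeros in $\mathcal R$.

Integrating (\ref{canon}) in $\xi$, and using (\ref{total}) and (\ref{jost-bound}), we find
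$$
-\int_\R\log|b_X(\xi+iy)|\,d\xi=2\pi\sum_{\zeta\in\Lambda(b_X)}\min(y,\im\zeta)+\pi\mu_{b_X}(\R)\leq\frac\pi2\|Q\|_{L^2(|x|>X)}^2 .
$$
Take logarithms in (\ref{lower}), integrate over $I$, and let $y\to0$. By (\ref{canon}) and Fatou's lemma, $\mu_Q({\rm int}\,I)\leq\frac12\|Q\|^2_{L^2(|x|>X)}$. Since $X$ is arbitrary, this measure is zero. As $I$ and $R$ are also arbitrary, the assertions about the spectrum follow. If $v=\infty$, no spectrum is left, and $Q=0$ by (\ref{trace}).
\end{proof}

\subsection{Step 3: Profiles with nonzero velocity}

A point mass of $\mu_Q$ at $\xi_0$ travels with the same velocity as the profile, so Step 2 does not detect it. We remove it by a Wronskian argument, modeled on the proof of the Mason--Stothers theorem for polynomials.

We use the notion of mean type. For a bounded analytic function $f\not\equiv0$ in a half-plane $H=\{\im p>p_0\}$, put
$$
\omega(f):=-\limsup_{s\to\infty}s^{-1}\log|f(is)| .
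$$
By Nevanlinna's factorization \cite[Chapter 1]{dB}, $0\leq\omega(f)<\infty$ and
\begin{equation}\label{type}
\omega(fg)=\omega(f)+\omega(g),\qquad|f(p)|\leq e^{-\omega(f)(\im p-p_0)}\sup_H|f| .
\end{equation}
The same definition applies to $\C^2$-valued $f$, and gives the minimum of $\omega$ over the nonzero components. For a linear functional $\ell$ on $\C^2$, we have $\omega(\ell f)=\omega(f)$ unless $\ell$ lies in a certain proper subspace.

\begin{lemma}\label{lem-atom}
Every limit profile with velocity $v\neq0$ is a multisoliton.
\end{lemma}

\begin{proof}
We may assume $0<v<\infty$, so that $\xi_0<0$. We use the variable $p=-1/(\lambda-\xi_0)$, in which the half-planes $H$ correspond to discs tangent to $\R$ at $\xi_0$. Since $\im p=y/|\lambda-\xi_0|^2$, the factorization (\ref{canon}) gives $\omega(a)=\mu_a(\{\xi_0\})$ for $a\in\mathcal A$. By Lemma \ref{lem-local}, it suffices to prove $\omega(a_Q)=0$.

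For every $f\in L^2(\R)$ we have
\begin{equation}\label{no-common}
\omega(u_f^\pm(0))=0 .
\end{equation}
Indeed, $|u^+_{f,2}(X)|\leq e^{2Xy}|u_f^+(0)|$. Hence $\omega(u_f^+(0))\leq\omega(u^+_{f,2}(X))\leq\frac12\|f\|^2_{L^2(X,\infty)}$ for every $X>0$, and similarly for $u_f^-$.

Next we construct a second solution of the Lax pair in $\Pi$. Let $I=[\frac32\xi_0,\frac12\xi_0]$, and let $\mathcal R$ be the interior of $I\times[0,1]$. For $P=(t,x)\in\Pi$ and $s\geq t$, Lemma \ref{lem-sharp} applies to the pair $(P,(s,0))$ with a fixed $\delta$. Choose a sequence $s\to\infty$ along which
$$
\chi(P):=\lim_{s\to\infty}e^{i\theta(P-(s,0))}T(P,(s,0))e_1
$$
exists in $\mathcal R$ for $P=O$, and hence for all $P$. Then $\chi(P)=e^{i\theta(P)}T(P)\chi(O)$, and $|\chi(P)|\leq C$ on $\mathcal R$ uniformly in $P\in\Pi$. By (\ref{T2}),
$$
d:=\det(\chi(P),u^+(P))=\lim_{s\to\infty}u_2^+(s,0)
$$
does not depend on $P$. It is the restriction of a function in $\mathcal A$, so $d\not\equiv0$. By Lemma \ref{lem-left} and (\ref{alpha}), along a subsequence,
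\begin{equation}\label{limits}
\chi(P_n)\to\chi_\infty=\beta u_Q^-(0),\quad u^+(P_n)\to u_\infty=\alpha_+u_Q^+(0),\quad d=\beta\alpha_+a_Q .
\end{equation}

Choose $p_0$ so that the half-plane $\im p>p_0-1$ corresponds to a subset of $\mathcal R$. Primes will denote derivatives in $p$. By Cauchy's estimate, a function $f$ bounded in $\mathcal R$ satisfies $|f'|\leq\sup_{\mathcal R}|f|$ on $H$, and $f'=O(e^{-\omega(f)\im p})$ there.

Fix a vector $e\in\C^2$ and a functional $\ell$. By Cramer's rule,
$$
d\,e=\det(e,u^+(O))\,\chi(O)+\det(\chi(O),e)\,u^+(O).
$$
Apply $\ell T(P_n)$ and put $\theta_n=\theta(P_n)$. We obtain
\begin{equation}\label{abc}
d\cdot\ell T(P_n)e=\exp(-i\theta_n)f_n+\exp(i\theta_n)g_n,
\end{equation}
where the functions
$$
f_n=\det(e,u^+(O))\,\ell\chi(P_n),\qquad g_n=\det(\chi(O),e)\,\ell u^+(P_n)
$$
are bounded in $\mathcal R$ uniformly in $n$. Denote their limits by $f_\infty$ and $g_\infty$. The Wronskian of the two terms on the right of (\ref{abc}) is
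$$
\mathcal W_n=2i\theta_n'f_ng_n+f_ng_n'-f_n'g_n,\qquad\theta_n'=\frac{x_n+4\lambda t_n}{p^2}.
$$
Thus $\mathcal W_n/t_n$ is bounded on $H$ uniformly in $n$, and it converges to $-8ip^{-3}f_\infty g_\infty$.

By (\ref{abc}), $\mathcal W_n$ is also the Wronskian of $d\cdot\ell T(P_n)e$ and $\exp(i\theta_n)g_n$. For fixed $n$, the entire functions $T(P_n)$ and $\exp(i\theta_n)$ are bounded in $\mathcal R$. So $\mathcal W_n=O(\exp(-\omega_0\im p))$ with $\omega_0=\omega(d)+\omega(\chi(O))$, and with a constant depending on $n$. The inequality in (\ref{type}) makes this bound uniform:
$$
|\mathcal W_n|/t_n\leq C\exp(-\omega_0\im p)\quad\mbox{on }H .
$$
In the limit, $\omega(f_\infty g_\infty)\geq\omega_0$. Choose $e$ and $\ell$ outside the finitely many exceptional subspaces for the vectors involved. By (\ref{type}) and (\ref{no-common}), the last inequality becomes
$$
\omega(\chi_\infty)+\omega(u_\infty)\geq\omega(d).
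$$
On the other hand, (\ref{limits}) gives $a_Q\,(\ell\chi_\infty)(\ell u_\infty)=d\,(\ell u_Q^-(0))(\ell u_Q^+(0))$. Hence
$$
\omega(a_Q)+\omega(\chi_\infty)+\omega(u_\infty)=\omega(d),
$$
and therefore $\omega(a_Q)=0$.
\end{proof}

\begin{lemma}\label{lem-line}
Every limit profile of an $H^1$ solution of the cubic NLS on the line is a multisoliton.
\end{lemma}

\begin{proof}
The line is the balanced graph with $N=2$, so Lemma \ref{lem-atom} covers $v\neq0$. If $v=0$, apply it to the boosted solution $e^{i(x-t)}q(t,x-2t)$. Up to a constant phase, $e^{ix}Q$ is a limit profile of this solution with velocity $2$. Multiplication by $e^{ix}$ only translates the measure $\mu_Q$.
\end{proof}

\subsection{Step 4: The exceptional times}

The graph has no Galilean symmetry. However, on any late time interval of fixed length, $q$ is locally close to a solution on the line, and we use this to transfer Lemma \ref{lem-line}.

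Let $\mathcal B$ be a closed ball of $H^1(\R)$ containing all $q(t)$. It is compact in the metric $\sup_xe^{-|x|}|f(x)-g(x)|$, which induces locally uniform convergence. Distances below refer to this metric. Let $\Omega\subset\mathcal B$ be the compact set of all limit profiles of $q$, and let $\Omega_0\subset\Omega$ consist of the multisolitons. Note that $0\in\Omega_0$. We write $Q(s)$ for the solution on the line with datum $Q$.

We need two consequences of (\ref{forced}) and (\ref{dissipation}). First, (\ref{profile}) implies that
\begin{equation}\label{flow}
q(t_n+s,x_n+x)\to Q(s,x)\quad\mbox{locally uniformly on }\R^2 .
\end{equation}
Indeed, $\partial_t\Psi$ is bounded in the dual of $H^1_\Gamma$, so $\|q(t)-q(s)\|_{L^\infty}\leq C|t-s|^{1/4}$ by interpolation. The sequence in (\ref{flow}) is therefore precompact. The source in (\ref{forced}), applied to a test function $\phi$ supported in $t\geq t_0$, is at most $C\varrho(t_0)\|\phi(\cdot,0)\|_{L^2}$. So every limit solves the NLS on the line and lies in $L^\infty_tH^1_x$. Such solutions are unique by the $L^2$ estimate for differences. The same argument shows that the flow on the line is continuous on $\Omega$. By (\ref{flow}), $\Omega$ is invariant under this flow and under translations.

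Second, the local conservation of mass gives, for Lipschitz $0\leq\phi\leq1$ and $s\geq0$,
\begin{equation}\label{local-mass}
\left|\int\phi\,|q(t+s)|^2dx-\int\phi\,|q(t)|^2dx\right|\leq Cs\|\phi'\|_{L^\infty}+C\sqrt s\,\varrho(t).
\end{equation}

\begin{lemma}\label{lem-density}
The set $\Omega_0$ is closed. The function $\gamma(t):=\sup_x\dist(q(t,\cdot+x),\Omega_0)$ tends to zero as $t\to\infty$ outside a set of density zero.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-jost}(c) and Theorem \ref{thm-vertex}, $\Lambda(Q)\subset\Lambda_j$ for every $Q\in\Omega$. Let $Q_n\in\Omega_0$ converge to $Q$. Along a subsequence, the multiplicity in $\Lambda(Q_n)$ of each point of $\Lambda_j$ is eventually constant. By dominated convergence in (\ref{canon}), the limit of $a_{Q_n}$ has zero measure $\mu$. So does its factor $a_Q$. Thus $\Omega_0$ is closed.

Fix $\epsilon,h>0$. Call $t\in h\mathbb N$ \emph{bad} if there is $x(t)$ such that $f_t:=q(t,\cdot+x(t))$ has distance at least $\epsilon$ from $\Omega_0$. We claim that the number of bad times in $[0,T]$ is $o(T)$. Suppose instead that it is at least $\delta T_n$ along a sequence $T_n\to\infty$. Along a subsequence, the averages of the point masses at $f_t$ over these times converge to a probability measure $\nu$ on $\mathcal B$. This measure is supported in $\Omega$.

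By Lemma \ref{lem-line} and the invariance of $\Omega$, the closed sets
$$
\Omega^R=\big\{Q\in\Omega:\ \dist(Q(s,\cdot+x),\Omega_0)\leq\epsilon/2\ \mbox{ for all }s\geq R,\ x\in\R\big\}
$$
increase to $\Omega$ as $R\to\infty$. Fix $R$ with $\nu(\Omega^R)>\frac12$. Since $0\in\Omega_0$, there are $m_0>0$ and $X_0$, depending only on $\epsilon$ and $\mathcal B$, such that $\|f_t\|^2_{L^2(-X_0,X_0)}\geq m_0$ for all bad $t$.

Let $S>R$. By (\ref{local-mass}), we can choose $X\geq X_0$ and $t_0$ such that
\begin{equation}\label{mass-back}
\int_{|x-x(t)|<2X}|q(t')|^2dx\geq\frac{m_0}{2}\qquad\mbox{if $t$ is bad and }\ t_0\leq t'\leq t\leq t'+S .
\end{equation}
By (\ref{flow}) and compactness, after increasing $t_0$, there is an open set $\mathcal U\supset\Omega^R$ in $\mathcal B$ with the following property. If $t\geq t_0$ is bad and $f_t\in\mathcal U$, then
$$
\dist\big(q(t+s,\cdot+x(t)+x),\Omega_0\big)<\epsilon\qquad\mbox{for }R\leq s\leq S,\ |x|\leq4X .
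$$
Call such bad times \emph{typical}. Since $\nu(\mathcal U)>\frac12$, there are at least $\delta T_n/2$ typical times in $[0,T_n]$ for large $n$.

Consider a time interval of length $S$ beyond $t_0$, and typical times in it that are at least $R$ apart. By the choice of $\mathcal U$, their positions $x(t)$ are more than $4X$ apart. Apply (\ref{mass-back}) with $t'$ the left end of the interval. It shows that there are at most $n_0=2\sup_t\|q(t)\|_{L^2}^2/m_0$ such times. Hence the interval contains at most $n_0(2R/h+1)$ typical times altogether. Letting $n\to\infty$, we obtain
$$
\frac\delta2\leq\frac{n_0(2R/h+1)}{S}.
$$
Neither $n_0$ nor $R$ depends on $S$, so this fails for large $S$. The claim is proved.

The function $\gamma$ is uniformly continuous. Taking $h$ small, we see that $\{\gamma\geq2\epsilon\}$ has density zero for every $\epsilon>0$. The usual diagonal argument gives one set of density zero outside which $\gamma\to0$.
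\end{proof}

\subsection{Step 5: Counting the eigenvalues}

Let $f$ range over a bounded set of $H^1(\R)$, and let $y$ be large. By (\ref{jost-bound}), the Weyl function $m_f=u_{f,1}^+/u_{f,2}^+$ is then well defined and bounded in $L^2\cap L^\infty$. It solves the Riccati equation $m'=-2i\lambda m+f+\bar fm^2$, and $(\log u_2^+)'=-\bar fm$. Thus
\begin{equation}\label{riccati}
m_f=-K(f+\bar fm_f^2),\qquad\log a_f=\int_\R\bar fm_f\,dx .
\end{equation}

\begin{lemma}\label{lem-product}
Let $Q\in H^1(\R)$, and let $r_n$ be bounded in $H^1(\R)$ and tend to zero locally uniformly. Then $a_{Q+r_n}-a_Qa_{r_n}\to0$ locally uniformly in $\C^+$.
\end{lemma}

\begin{proof}
By Vitali's theorem it suffices to consider large $y$. By Lemma \ref{lem-jost}(c), $m_{r_n}\to0$ pointwise. So both $r_n$ and $m_{r_n}$ tend to zero pointwise, boundedly, and weakly in $L^2$. Put $\Delta_n=m_{Q+r_n}-m_Q-m_{r_n}$. By (\ref{riccati}),
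$$
\|\Delta_n\|_{L^2}\leq\frac Cy\|\Delta_n\|_{L^2}+\frac1{2y}\big\|(\bar Q+\bar r_n)(m_Q+m_{r_n})^2-\bar Qm_Q^2-\bar r_nm_{r_n}^2\big\|_{L^2}.
$$
After expansion, each term in the last norm has a factor $Q$ or $m_Q$, and a factor $r_n$ or $m_{r_n}$. It tends to zero by dominated convergence. Hence $\Delta_n\to0$ in $L^2$, and
$$
\log a_{Q+r_n}-\log a_Q-\log a_{r_n}=\int\big((\bar Q+\bar r_n)\Delta_n+\bar Qm_{r_n}+\bar r_nm_Q\big)dx\to0 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-resolution}]
Let $\mathcal E$ be the union over $j\in J$ of the sets from Lemma \ref{lem-density}. We use the profile decomposition of \cite[Proposition 3.1]{HK}. It states that a bounded sequence in $H^1(\R)$ has a subsequence of the form $\sum_{k\leq l}Q^k(\cdot-x_n^k)+r_n^l$, with mutually diverging centers and $\lim_l\limsup_n\|r_n^l\|_{L^4}=0$. Moreover, the squared $L^2$ norms of the terms, and those of their derivatives, are asymptotically additive. Since $\|r\|_{L^\infty}^3\leq C\|r\|_{L^4}^2\|r'\|_{L^2}$, we obtain (\ref{decomp}). It follows that $q_j(t_n,\cdot+x_n^k)\to Q^k$ locally uniformly. We may also assume that $a_{q_j(t_n)}\to a_j^*$, and that each $x_n^k/t_n$ converges in $[-\infty,\infty]$.

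By Lemma \ref{lem-product}, translation invariance, and induction on $l$,
\begin{equation}\label{factor}
a_j^*=a_{Q^1}\cdots a_{Q^l}\,b_l,\qquad b_l=\lim_{n\to\infty}a_{r_n^l}\in\mathcal A .
\end{equation}
By Lemma \ref{lem-jost}(a) and Hurwitz's theorem, $b_l$ has no zeros with $y>\limsup_n\|r_n^l\|_{L^\infty}$. Since $\Lambda(a_j^*)=\Lambda_j$, letting $l\to l_*$ proves (i).

Part (ii) is Lemma \ref{lem-local}. In (iii), the statement about arbitrary sequences follows from Lemmas \ref{lem-local} and \ref{lem-atom}. If $\mu_\infty(\{0\})=0$, then $\mu_{Q^k}(\{0\})=0$ by (\ref{factor}). If the times lie outside $\mathcal E$, then $Q^k\in\Omega_0$ by Lemma \ref{lem-density}. Finally, (iv) follows from Theorem \ref{thm-vertex}(i), and from the evenness of $q_j$ in the strict case.
\end{proof}

\section{Proof of Theorem \ref{thm-escape}}

Negative energy forces the presence of a large eigenvalue. This is a consequence of the trace formula for the energy (see \cite{KT}), and we derive the inequality that we need directly in $H^1$.

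\begin{lemma}\label{lem-energy}
If $f\in H^1(\R)$ and $\im\zeta\leq\eta/2$ for all $\zeta\in\Lambda(f)$, then $E(f)+\frac13\eta^2M(f)\geq0$.
\end{lemma}

\begin{proof}
Let $\lambda=iy$ and $y\to\infty$. The real part of the Fourier symbol of $K$ is $2y/(4y^2+k^2)$. Also, $2yK$ tends strongly to the identity in $L^2$ and in $L^4$, so that $2y\,m_f\to-f$ in $L^4$. By (\ref{riccati}),
$$
\log|a_f(iy)|=-\re\int\bar fKf\,dx-\re\int\bar fK(\bar fm_f^2)\,dx=-\frac{M(f)}{2y}+\frac{E(f)}{8y^3}+o(y^{-3}).
$$
On the other hand, (\ref{canon}) and (\ref{trace}) give, for $y>\eta$,
$$
\log|a_f(iy)|+\frac{M(f)}{2y}\geq\sum_{\zeta\in\Lambda(f)}\Big(\frac{2\im\zeta}{y}-\log\frac{y+\im\zeta}{y-\im\zeta}\Big).
$$
Multiplying by $8y^3$ and letting $y\to\infty$, we get $E(f)\geq-\frac{16}3\sum(\im\zeta)^3$. The lemma now follows from (\ref{trace}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-escape}]
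Let $\eta/2$ be the largest imaginary part of a point of $\bigcup_j\Lambda_j$, with $\eta=0$ if this set is empty. The maximum exists by (\ref{total}). In the decomposition (\ref{decomp}) the mass and the kinetic energy are asymptotically additive, and the remainder is small in $L^4$. Lemma \ref{lem-energy}, applied to each profile, therefore gives
$$
\liminf_{n\to\infty}\Big(E(q_j(t_n))+\frac{\eta^2}3M(q_j(t_n))\Big)\geq0 .
$$
Since $\sum w_jE(q_j)=2E$ and $\sum w_jM(q_j)=2M$, we get $\eta^2\geq-3E/M$. By (\ref{below}), $\eta>M/w$.

Choose $j$ and $\zeta\in\Lambda_j$ with $\im\zeta=\eta/2$. As $q_j$ is even, $\Lambda_j$ is symmetric about $i\R$, and we may take $v:=-4\re\zeta\geq0$. Let $t_n\to\infty$. By Theorem \ref{thm-resolution}, along a subsequence, $\zeta$ is an eigenvalue of a profile $Q$ whose centers satisfy $x_n/t_n\to v$. By (\ref{trace}), $M(Q)\geq2\eta$.

If $x_n$ had a bounded subsequence, then by Theorem \ref{thm-vertex}(i) a translate of $Q$ would be a local limit of every $q_k(t_n)$. This would give $2M\geq2\eta w$, which is false. So $|x_n|\to\infty$. If $v>0$, then $x_n\to+\infty$. If $v=0$, we arrange this by reflection, which fixes $\zeta$. Thus $Q$ is a limit of translates of $\psi_j(t_n)$, and $M\geq2\eta w_j$. It follows that $w_j<w/2$, so $j\neq1$. Theorem \ref{thm-resolution}(iii) shows that $Q$ is a multisoliton in the stated cases.

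Condition (\ref{below}) is open. To see that it holds arbitrarily near $\Phi_1$, we use the cubic term found in \cite{KP1}. Let $\phi=\sech$ and $\psi_j=\phi+c\,s_j\phi'$, where $s_1=w_*$ and $s_j=-w_1$ for $j\geq2$. These data belong to $H^1_\Gamma$ because $\phi'(0)=0$. Since $\sum w_js_j=0$, we have $M=w+O(c^2)$, and hence
$$
E+\frac{M^3}{3w^2}=E+M-\frac{2w}3+O(c^4).
$$
The functional $E+M$ equals $2w/3$ at $c=0$. Its terms of order $c$ and $c^2$ vanish, because $\phi''=\phi-2\phi^3$ and $\phi'(0)=0$. Therefore
$$
E+\frac{M^3}{3w^2}=-4c^3\,w_1w_*(w_*^2-w_1^2)\int_0^\infty\phi\,(\phi')^3dx+O(c^4).
$$
The coefficient of $c^3$ is nonzero, so (\ref{below}) holds for all small $c$ of one sign.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACFN1} R. Adami, C. Cacciapuoti, D. Finco, and D. Noja, Fast solitons on star graphs, Rev. Math. Phys. 23 (2011), 409--451.

\bibitem{ACFN2} R. Adami, C. Cacciapuoti, D. Finco, and D. Noja, On the structure of critical energy levels for the cubic focusing NLS on star graphs, J. Phys. A 45 (2012), 192001.

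\bibitem{AST} R. Adami, E. Serra, and P. Tilli, NLS ground states on graphs, Calc. Var. Partial Differential Equations 54 (2015), 743--761.

\bibitem{AIMMU} K. Aoki, T. Inui, H. Miyazaki, H. Mizutani, and K. Uriya, Asymptotic behavior for the long-range nonlinear Schr\"odinger equation on star graph with the Kirchhoff boundary condition, arXiv:2006.13490.

\bibitem{BLM} D. Bilman, L. Ling, and P. D. Miller, Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy, Duke Math. J. 169 (2020), 671--760.

\bibitem{BJM} M. Borghese, R. Jenkins, and K. D. T.-R. McLaughlin, Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation, Ann. Inst. H. Poincar\'e C 35 (2018), 887--920.

\bibitem{dB} L. de Branges, Hilbert Spaces of Entire Functions, Prentice-Hall, 1968.

\bibitem{CN} M. Caliaro and D. Noja, Confinement and orbital stability of solitons of the NLS equation on metric graphs, arXiv:2603.09775.

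\bibitem{DP} P. Deift and J. Park, Long-time asymptotics for solutions of the NLS equation with a delta potential and even initial data, Int. Math. Res. Not. (2011), 5505--5624.

\bibitem{Domar} Y. Domar, On the existence of a largest subharmonic minorant of a given function, Ark. Mat. 3 (1957), 429--440.

\bibitem{FIS} A. S. Fokas, A. R. Its, and L.-Y. Sung, The nonlinear Schr\"odinger equation on the half-line, Nonlinearity 18 (2005), 1771--1822.

\bibitem{HK} T. Hmidi and S. Keraani, Blowup theory for the critical nonlinear Schr\"odinger equations revisited, Int. Math. Res. Not. (2005), 2815--2828.

\bibitem{KP1} A. Kairzhan and D. E. Pelinovsky, Nonlinear instability of half-solitons on star graphs, J. Differential Equations 264 (2018), 7357--7383; arXiv:1706.00060.

\bibitem{KP2} A. Kairzhan and D. E. Pelinovsky, Spectral stability of shifted states on star graphs, J. Phys. A 51 (2018), 095203.

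\bibitem{KPG} A. Kairzhan, D. E. Pelinovsky, and R. H. Goodman, Drift of spectrally stable shifted states on star graphs, SIAM J. Appl. Dyn. Syst. 18 (2019), 1723--1755.

\bibitem{KV} R. Killip and M. Vi\c{s}an, Orbital stability of KdV multisolitons in $H^{-1}$, arXiv:2009.06746.

\bibitem{KT} H. Koch and D. Tataru, Multisolitons for the cubic NLS in 1-d and their stability, arXiv:2008.13352.

\bibitem{Noja} D. Noja, Nonlinear Schr\"odinger equation on graphs: recent results and open problems, Philos. Trans. R. Soc. A 372 (2014), 20130002.

\bibitem{Pazy} A. Pazy, Semigroups of Linear Operators and Applications to Partial Differential Equations, Springer, 1983.

\bibitem{Remling} C. Remling, The absolutely continuous spectrum of Jacobi matrices, Ann. of Math. 174 (2011), 125--171.

\bibitem{Sobirov} Z. Sobirov, D. Matrasulov, K. Sabirov, S. Sawada, and K. Nakamura, Integrable nonlinear Schr\"odinger equation on simple networks: connection formula at vertices, Phys. Rev. E 81 (2010), 066602.

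\bibitem{ZS} V. E. Zakharov and A. B. Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, Soviet Phys. JETP 34 (1972), 62--69.

\end{thebibliography}

\end{document}
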